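\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ex}{\mathbb E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\del}{\delta}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\begin{document}

\title[Multiscaled wave packets and unconditional bases]
{Multiscaled wave packets, unconditional bases, and Hardy spaces on
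bounded symmetric domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 46B15, 32A35; Secondary 32M15, 42B15, 42C40}
\keywords{Hardy spaces, bounded symmetric domains, unconditional
bases, Szeg\H o projection, Paley--Wiener spaces, Besicovitch sets}

\begin{abstract}
Let $D$ be a bounded symmetric domain and $1\le p<\infty$. We prove
that the Hardy space $H^p(D)$ has an unconditional basis if and only
if $p=2$ or $D$ is a product of Euclidean balls. In all other cases
it has no local unconditional structure, and so it is not isomorphic
to a complemented subspace of any Banach lattice. The same
conclusion holds, for $p\neq 2$, for the Paley--Wiener space of a
ball in $\R^n$, $n\ge2$; this strengthens Fefferman's ball multiplier
theorem. We also obtain unboundedness of the Szeg\H o projection on
$L^p$, $p\ne2$, for all irreducible domains of higher rank, of tube
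type or not. The proofs use wave packets with a matrix-valued
scaling parameter.
\end{abstract}

\maketitle

\section{Introduction}

Wavelet expansions converge unconditionally in many classical
function spaces, and Hardy spaces provided some of the first
examples. Consider the unit disc. For $1<p<\infty$, the Szeg\H o
projection maps $L^p$ boundedly onto $H^p$, and $H^p$ is isomorphic
to $L^p$ \cite{Bo}. It therefore inherits an unconditional basis from
the Haar system. For $p=1$, there is no bounded projection of $L^1$
onto $H^1$. Nevertheless, $H^1$ has an unconditional basis. This was
proved by Maurey \cite{Ma}, and Carleson \cite{Ca} constructed such a
basis of wavelet type. Wojtaszczyk \cite{Wo} extended these results
to the unit ball of $\C^n$.

Balls are the bounded symmetric domains of rank one. What happens in
higher rank, for instance, on the unit ball of the space of
$m\times n$ matrices? The $L^p$ theory of the Szeg\H o projection on
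such domains is among the problems discussed by Stein \cite{St}. For
irreducible domains of tube type and rank at least two, Fefferman's
theorem \cite{Fe} implies that this projection is unbounded when
$p\ne2$. See also \cite{BB}, and \cite{BG}, where all nontrivial
$L^p$--$L^q$ bounds for these domains are disproved. These results
describe the position of $H^p$ inside $L^p$. As the example of $H^1$
shows, they leave open whether $H^p$ itself has an unconditional
basis, and also whether it is isomorphic to $L^p$. These are basic
questions in the Banach space theory of analytic functions, for which
we refer to \cite{Pe}. As far as we know, they have not been decided
for any irreducible domain of higher rank and any exponent
$1<p<\infty$, $p\neq2$; nor has the first one for $p=1$.

We answer both questions for all bounded symmetric domains $D$. Our
main result, Theorem \ref{main}, says that
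\begin{quote}
{\it for $1\le p<\infty$, $p\ne 2$, the space $H^p(D)$ has an
unconditional basis if and only if $D$ is a product of balls.}
\end{quote}
In the remaining cases, $H^p(D)$ does not even have local
unconditional structure. Thus no system of atoms in $H^p(D)$, however
chosen, gives a linear unconditionally convergent expansion of all
its elements. We prove the same for the space of $L^p$ functions with
spectrum in a ball, or in any closed set whose boundary contains a
curved piece. Fefferman's theorem amounts to the weaker statement
that this space is not complemented in $L^p$. Other subspaces of
$L^p$ without local unconditional structure are known. For large $p$,
translation invariant ones were obtained by Pisier \cite{Pi} from
thin sets of characters. For $1<p<2$, the examples known to us are
built for the purpose; see \cite{Ket}, \cite{KT}.

The scaling in our method resembles the idea of \'Olafsson,
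Ournycheva, and Rubin \cite{OOR} to take a positive definite matrix
$a$, instead of a number, as the scale of a wavelet. Their wavelets
on a matrix space have the form $w(ua^{-1/2})$. This kind of scaling
is built into the Hardy space. In the unbounded realization of a
matrix ball, the component of a holomorphic function with frequency
$\xi$ is
\be\label{fock}
F(u\xi^{1/2})\exp(-\|u\xi^{1/2}\|^2),
\ee
where $u$ is a rectangular matrix, $\|\cdot\|$ is the
Hilbert--Schmidt norm, $F$ is entire, and $\xi$ is a positive
definite matrix. In rank one, $\xi$ is a number and all these
Gaussians have the same shape. In higher rank, one profile can be
stretched along a continuum of directions, and the resulting wave
packets can be arranged in a Besicovitch configuration. We use such
configurations to test an arbitrary unconditional expansion.

Section 2 collects the prerequisites. In Section 3 we construct
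Besicovitch families of lines with sharp bounds for their overlap.
Section 4 contains a general criterion for the absence of local
unconditional structure. In Section 5 we apply it in two ways, first
to curved spectra and tube domains, and then to the remaining
symmetric domains.

\section{Preliminaries}

\subsection{Notation and unconditional structure}
All Banach spaces are complex. Throughout, $1\le p<\infty$ and
$1/p+1/p'=1$. We write $(f,g)=\int f\bar g$, and $\cS$ stands for the
Schwartz space. The spectrum of $f$ is the support of
$\hat f(\xi)=\int e^{-ix\cdot\xi}f(x)\,dx$. The letter $c$ denotes
constants which may depend on $p$ and on the dimension, and may
change from line to line.

A Banach space $X$ has {\it local unconditional structure} (l.u.st.)
with constant $K$, in the sense of Gordon and Lewis \cite{GL}, if for
every finite-dimensional subspace $X_0\subset X$ there are finitely
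many functionals $\lambda_\mu\in X_0^*$ and vectors $\psi_\mu\in X$
such that
\be\label{lust}
f=\sum_\mu\lambda_\mu(f)\psi_\mu,\qquad
\Big\|\sum_\mu \alpha_\mu\lambda_\mu(f)\psi_\mu\Big\|\le K\|f\|
\ee
whenever $f\in X_0$ and $|\alpha_\mu|\le1$. Banach lattices and
spaces with an unconditional basis have l.u.st. The property is
preserved by isomorphisms and passes to complemented subspaces; see
\cite[Chapter 17]{DJT}.

Suppose that $X\subset L^p$ and (\ref{lust}) holds. For $f\in X_0$
and $g\in L^{p'}$, we set
\[
[f,g]=\sum_\mu|\lambda_\mu(f)|\,|(\psi_\mu,g)|.
\]
By (\ref{lust}),
\be\label{triv}
|(f,g)|\le[f,g]\le K\|f\|_p\|g\|_{p'}.
\ee
The next lemma is a form of the Grothendieck--Krivine inequality
\cite[Theorem 1.f.14]{LT}. Square function arguments of this kind
were applied to l.u.st. in \cite{JLS}.

\begin{lemma}\label{sq}
For finite families $f_j\in X_0$ and $g_j\in L^{p'}$,
\[
\sum_j[f_j,g_j]\le cK\,\Big\|\Big(\sum_j|f_j|^2\Big)^{1/2}\Big\|_p\,
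\Big\|\Big(\sum_j|g_j|^2\Big)^{1/2}\Big\|_{p'} .
\]
\end{lemma}

\begin{proof}
Let $F=\sum_j\pm f_j$ with independent random signs, and let
$\beta_\mu=(\sum_j|(\psi_\mu,g_j)|^2)^{1/2}$. By the Cauchy--Schwarz
and Khintchine inequalities, the left-hand side is at most
$c\,\Ex\sum_\mu|\lambda_\mu(F)|\beta_\mu$. Write the vector
$(g_j(x))_j$ as $G(x)\omega(x)$, where $G\ge0$ and $\omega(x)$ is a
unit vector of $\ell^2$. For suitable unit vectors $\omega_\mu$,
\[
\sum_\mu|\lambda_\mu(F)|\beta_\mu=\sum_\mu\int|\lambda_\mu(F)|\,
\psi_\mu(x)G(x)\,\langle\omega_\mu,\omega(x)\rangle\,dx .
\]
If the inner products are replaced by products $\alpha_\mu h(x)$ of
scalars bounded by $1$, then, by (\ref{lust}), the modulus of the sum
is at most $K\|F\|_p\|G\|_{p'}$. Grothendieck's inequality gives the
same bound for the sum itself, up to an absolute factor. Finally,
$\Ex\|F\|_p\le c\,\|(\sum|f_j|^2)^{1/2}\|_p$ by Khintchine's
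inequality.
\end{proof}

\subsection{Hardy spaces on symmetric domains}\label{s22}
Let $D$ be a bounded symmetric domain in its circular realization,
and let $\Sigma$ be its Shilov boundary with the invariant
probability measure. The Hardy space $H^p(D)$ is the closure of the
holomorphic polynomials in $L^p(\Sigma)$. The irreducible domains of
rank one are the Euclidean balls.

Let $D$ be irreducible of rank $r$. We need the following standard
facts.

\smallskip
(A) (\cite{KW}, \cite[Chapter V]{Sa}.) There is a biholomorphic map
$\mathcal C$, the Cayley transform, from a Siegel domain
\[
\cD=\{(u,\zeta)\in E\times V_\C:\ \operatorname{Im}\zeta-\Phi(u,u)\in\Omega\}
\]
onto $D$. Here $V$ is a simple Euclidean Jordan algebra of rank $r$
with unit $e$, determinant $\Delta$, and symmetric cone $\Omega$, and
$E$ is a finite-dimensional Hilbert space. The Hermitian map $\Phi$
satisfies $\xi\cdot\Phi(u,u)=\langle H_\xi u,u\rangle$, where
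$\xi\mapsto H_\xi$ is a unital Jordan homomorphism of $V$ into the
self-adjoint operators on $E$. The domain is of {\it tube type} if
$E=\{0\}$.

\smallskip
(B) (\cite{KS}.) Identify the distinguished boundary of $\cD$ with
$E\times V$ by $(u,t)\mapsto(u,t+i\Phi(u,u))$. Let $\tilde f(u,\xi)$
be the Fourier transform of $f(u,t)$ in the $t$-variable, and for
$\xi\in\Omega$ let
\[
\cF_\xi=\{F(u)\,e^{-\langle H_\xi u,u\rangle}\in L^2(E):\ F\text{ is entire}\}
\]
be the Fock space; cf. (\ref{fock}). The space $\cH^2$ of boundary
values of $H^2(\cD)$ consists of all $f\in L^2(E\times V)$ such that
$\tilde f(\cdot,\xi)\in\cF_\xi$ for almost all $\xi\in\Omega$, and
$\tilde f(\cdot,\xi)=0$ for almost all $\xi\notin\Omega$.

\smallskip
(C) (\cite{Ko}.) The map $\mathcal C$ extends biholomorphically to a
neighborhood of $\overline{\cD}$ and carries $E\times V$ onto a
subset of $\Sigma$ of full measure. The invariant measure pulls back
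to a multiple of $|J|^2\,du\,dt$, where
$J(u,\zeta)=\Delta(e-i\zeta)^{-(\dim D)/r}$. Moreover,
$J\in H^2(\cD)$ and $|J|\le1$ on $\cD$.

\smallskip
(D) (\cite[Chapter IV]{FK}.) If $r\ge2$, then $V$ contains orthogonal
primitive idempotents $e_1,e_2$ and an element $e_{12}$ such that
\[
a=(a_{ij})\mapsto a_{11}e_1+a_{22}e_2+a_{12}e_{12}
\]
is an embedding of the Jordan algebra of real symmetric $2\times2$
matrices.

\smallskip
We denote by $\cH_0$ the set of all $f\in\cH^2\cap\cS(E\times V)$
such that $\tilde f(u,\xi)$ vanishes for $\xi$ outside a compact
subset of $\Omega$.

\begin{lemma}\label{cay}
The space $H^p(D)$ is isometric to a closed subspace $X$ of
$L^p(E\times V)$ which contains $\cH_0$ and is contained in the
$L^p$-closure of $\cH^2\cap L^p$.
\end{lemma}

\begin{proof}
By (C), $UF=J^{2/p}\,F\circ\mathcal C$ is a multiple of an isometry
of $L^p(\Sigma)$ onto $L^p(E\times V)$. Let $X=UH^p(D)$. If $F$ is a
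polynomial, then $UF$ is bounded and holomorphic on $\cD$. The
dilates $J_\e(u,\zeta)=J(\e u,\e^2\zeta)$ belong to $H^2(\cD)$, are
bounded by $1$, and tend to $1$ as $\e\to0$. Hence
$J_\e\,UF\in\cH^2\cap L^p$ and $J_\e\,UF\to UF$ in $L^p$.

If $f\in\cH_0$, its holomorphic extension at the point
$(u,t+i\Phi(u,u)+iy)$ is a multiple of
$\int e^{it\cdot\xi}e^{-y\cdot\xi}\tilde f(u,\xi)\,d\xi$. This
decreases rapidly in $(u,t,y)\in E\times V\times\overline\Omega$.
Since $J^{-2/p}$ has polynomial growth, $F=U^{-1}f$ is a bounded
holomorphic function on $D$ which is continuous up to almost every
point of $\Sigma$. The functions $F(s\,\cdot)$, $s<1$, are uniform
limits of polynomials and converge to $F$ in $L^p(\Sigma)$ as
$s\to1$. Thus $f\in X$.
\end{proof}

\section{Besicovitch families of lines}

\subsection{The planar construction}
Consider a random affine function $\ell(x)$ on $\R$ with bounded
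coefficients. We call it {\it smooth} if $\ell=\ell_*+s$, where $s$
is a random constant which is independent of $\ell_*$ and has a
$C_c^\infty$ density. For each $x$, we denote by $\rho(x,\cdot)$ the
probability density of $\ell(x)$.

The construction below is a Perron tree in the binary form used by
Keich \cite{Kei}. For $p>2$ we attach independent random
perturbations to the vertices, in the spirit of \cite{BK}. This is
needed because the two bounds in (\ref{plan}) must match up to a
constant factor.

\begin{lemma}\label{planar}
Let $p\ne2$. There are a compact interval $I$, a nonempty open
interval $I'\subset I$, and a constant $c$ with the following
property. If $F\ge0$, $\int(1+|x|)F^p\,dx<\infty$, and $\eta>0$, then
for some smooth random affine function and some $\kappa>0$,
\be\label{plan}
\|F(x)\rho(x,y)^{1/2}\|_{L^p(\R^2)}\le\kappa\,(c\,\|F\|_{L^p(I)}+\eta),
\qquad
\sup_{x\in I'}\|\rho(x,\cdot)^{1/2}\|_{p'}\le \frac c\kappa .
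\ee
\end{lemma}

\begin{proof}
Fix affine functions $A,B$ and a large integer $k$. All constants
will be independent of $k$. Put
\[
w_i=w_i(x)=A(x)-\min(i/k,1)\,B(x),\qquad \del_i=2^{-i}/k .
\]
Binary words $v$ of length $|v|\le k$, including the empty one, are
the vertices of a tree. To each of them we attach a number
$U_v\in[0,1]$. Let $t=\sum_{i\ge1}\e_i2^{-i}$ be uniformly
distributed on $[0,1)$, and let $s$ be independent of $t$, with a
fixed density $h\in C_c^\infty(0,1)$, $h\le2$. We define
\[
\ell(x)=\sum_{i\ge1}\e_i2^{-i}w_i(x)
+\sum_{i=0}^k\del_i\,U_{\e_1\dots\e_i}+\del_ks .
\]
For a vertex $v=\e_1\dots\e_l$, let $\ell_v$ be the part of these two
sums with $i\le l$. Since $|w_i-w_l|\le(i-l)|B|/k$, for every $t$
whose expansion starts with $v$ we have
\be\label{loc}
\ell(x)=\ell_v(x)+w_l\sum_{i>l}\e_i2^{-i}+R,\qquad
|R|\le(2|B|+1)\,\del_l .
\ee
The remainder $R$ does not depend on $U_v$. The same formula, with
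the sum restricted to $i\le|u|$, holds for $\ell_u$ if $u$ is a
descendant of $v$.

If $A(x)/B(x)\in[0,1]$, then $|w_l|\le|B|/k$ for some $l\le k$. By
(\ref{loc}), $\ell(x)$ lies within $(3|B|+1)\del_l$ of one of $2^l$
points. Therefore
\be\label{small}
|\supp\rho(x,\cdot)|\le c\,(1+|B(x)|)/k\qquad
\text{if }A(x)/B(x)\in[0,1].
\ee
We shall combine this with H\"older's inequality
\be\label{hol}
\int\rho(x,y)^{q/2}dy\le|\supp\rho(x,\cdot)|^{1-q/2},\qquad 1\le q\le2 .
\ee

\smallskip
{\it The case $p<2$.} Take $A=(x+1)/2$, $B=x$, $U_v=0$, $I=[-1,1]$,
$I'=(0,1/3)$, and $\kappa=1$. For $x\in I'$, the sequence $w_i$ is
nonincreasing and $w_k\ge1/3$. In the identity
\[
\sum_{i\ge1}\e_i2^{-i}w_i=w_kt+\sum_{j=1}^{k-1}(w_j-w_{j+1})\sum_{i\le j}\e_i2^{-i},
\]
the last term is a nondecreasing function of $t$. Hence
$\rho(x,\cdot)\le3$, which gives the second bound in (\ref{plan}).
For $x\in I$, the support of $\rho(x,\cdot)$ has measure at most $5$.
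For $x\notin I$, we have $A/B\in[0,1]$. By (\ref{small}) and
(\ref{hol}),
\[
\iint F^p\rho^{p/2}\,dy\,dx\le c\int_IF^p\,dx
+c\,k^{p/2-1}\int(1+|x|)F^p\,dx ,
\]
and the first bound follows for large $k$.

\smallskip
{\it The case $p>2$.} Take $A=x$, $B=1$, $I=[0,1]$, $I'=(0,1)$, and
$\kappa=k^{1/2-1/p}$. For any choice of the $U_v$, the second bound
in (\ref{plan}) follows from (\ref{small}) and (\ref{hol}) with
$q=p'$. To get the first one, let the $U_v$ be independent and
uniformly distributed on $[0,1]$. The density $\rho$ is still taken
with respect to $t$ and $s$, and $\Ex$ refers to the $U_v$ only.

Fix $x$, and set
\[
m_l=\min(k,\,|x-l/k|^{-1}),\qquad M=M(x)=\max_{0\le l\le k}m_l .
\]
The points $l/k$ are $1/k$-separated and $M\le k$, so that
\be\label{ml}
\sum_{i=0}^km_i^2\le c\,kM,\qquad m_i\le(1+|i-l|)\,m_l .
\ee
Let $\rho_v(y)$ be the contribution to $\rho(x,y)$ of those $t$ which
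start with $v$. Thus $\rho_v=\rho_{v0}+\rho_{v1}$ for $|v|<k$. Let
$\Ex_v$ denote expectation over the variables attached to $v$ and to
its descendants. We claim that for every integer $j\ge1$,
\be\label{mom}
\Ex_v\,\rho_v(y)^j\le c_j\,m_l\,M^{j-1},\qquad l=|v|,\quad y\in\R .
\ee

Let $j=1$, and put $t_v=\sum_{i>l}\e_i2^{-i}\in[0,2^{-l})$.
Integration over $U_v$ alone gives a density bounded by
$\del_l^{-1}$. By (\ref{loc}), only those $t$ contribute for which
$w_lt_v$ lies in a fixed interval of length $7\del_l$. Hence
\[
\Ex_v\,\rho_v(y)\le\del_l^{-1}\min(2^{-l},7\del_l/|w_l|)\le7m_l .
\]
The same argument, with $s$ in place of $U_v$, shows that
$\rho_u\le c\,m_k\le cM$ if $|u|=k$, without taking expectations.

Now let $j\ge2$, and assume (\ref{mom}) for smaller exponents. We
have the telescoping identity
\be\label{tel}
\rho_v^j=\sum_{|u|=k}\rho_u^j+\sum_{i=l}^{k-1}\sum_{|u|=i}
\big[(\rho_{u0}+\rho_{u1})^j-\rho_{u0}^j-\rho_{u1}^j\big],
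\ee
where $u$ runs over $v$ and its descendants. The first sum is at most
$(cM)^{j-1}\rho_v$ and is covered by the case $j=1$.

Let $|u|=i<k$. The expression in brackets vanishes at $y$ unless
$\rho_{u0}(y)\rho_{u1}(y)\ne0$. The number $t_u$ is less than
$2^{-i-1}$ below $u0$ and at least $2^{-i-1}$ below $u1$. By
(\ref{loc}), both densities can be nonzero only if
\be\label{zone}
|y-\ell_u(x)-2^{-i-1}w_i|\le3\del_i .
\ee
This event is determined by the variables attached to $u$ and to its
ancestors. Given these variables, $\rho_{u0}$ and $\rho_{u1}$ are
independent. By the induction hypothesis, the conditional expectation
of the bracket is at most $c\,m_{i+1}^2M^{j-2}$.

We next count the vertices $u$ of length $i$ which satisfy
(\ref{zone}). For each $u$, integration over $U_v$ shows that the
probability of (\ref{zone}) is at most
$6\del_i/\del_l=6\cdot2^{l-i}$. These vertices correspond to the
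points $t'\in2^{-i}\Z\cap[0,2^{-l})$. By (\ref{loc}), the probability
is zero unless $w_lt'$ lies in a fixed interval of length $13\del_l$.
The number of such $t'$ is at most
\[
\min\big(2^{i-l},\,1+13\cdot 2^i\del_l/|w_l|\big)\le1+13\cdot2^{i-l}m_l/k .
\]
Thus the expected number of vertices in question is at most
$c\,(2^{l-i}+m_l/k)$. By (\ref{ml}), the expectation of the double
sum in (\ref{tel}) does not exceed
\[
c\,M^{j-2}\sum_{i=l}^{k-1}m_{i+1}^2\,(2^{l-i}+m_l/k)\le c\,m_lM^{j-1}.
\]
This proves (\ref{mom}).

We apply (\ref{mom}) at the root. By (\ref{loc}), the support of
$\rho(x,\cdot)$ lies in a nonrandom interval of length at most
$|x|+7/k\le8/m_0$. Hence $\Ex\int\rho^j\,dy\le8c_jM^{j-1}$. Since
$\int\rho\,dy=1$, Jensen's inequality extends this bound to
noninteger exponents, and we obtain
\[
\kappa^{-p}\,\Ex\iint F^p\rho^{p/2}\,dy\,dx\le
c\int F(x)^p\,\big(M(x)/k\big)^{p/2-1}dx .
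\]
Here $M(x)/k\le1$, and $M(x)/k\to0$ as $k\to\infty$ for $x\notin I$.
By dominated convergence, the first bound in (\ref{plan}) holds for
large $k$ and a suitable choice of the $U_v$.
\end{proof}

\subsection{Localization to a slab}
Let $Y=\R^d$. A {\it slab} is a set $\{x\in Y:x\cdot\omega\in I\}$,
where $\omega\ne0$ and $I$ is a bounded nondegenerate interval. By a
{\it line} we now mean a map
\[
\ell:Y\to Y,\qquad \ell(x)=b+\theta x,\qquad b\in Y,\quad\theta\in\R .
\]
Lines form a vector space. Fix $\vp\in\cS(Y)$ with $\|\vp\|_2=1$. For
a compactly supported probability measure $\nu$ on the space of lines
and $w\in\cS(Y)$, we set
\begin{gather*}
\rho_\nu(x,y)=\int|\vp(y-\ell(x))|^2\,d\nu(\ell),\\
\|w\|_{q,\nu}=\|w(x)\rho_\nu(x,y)^{1/2}\|_{L^q(Y\times Y)} .
\end{gather*}
This norm does not change if $\nu$ is translated by a fixed line
$\ell'$, as the substitution $y\mapsto y+\ell'(x)$ shows.

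\begin{theorem}\label{slab}
Let $p\ne2$. Every slab $S\subset Y$ contains an open slab $S'$ such
that for all $f\in\cS(Y)$ and $g\in C_c^\infty(S')$,
\[
\inf_\nu\,\|f\|_{p,\nu}\,\|g\|_{p',\nu}\le c\,\|f\|_{L^p(S)}\,\|g\|_{p'},
\]
the infimum being taken over finitely supported probability measures.
\end{theorem}

\begin{proof}
After a rotation, $S=\{x=(x_1,x'):x_1\in I\}$. Lemma \ref{planar} is
valid for any interval $I$, by an affine change of variable and a
change of $\kappa$. Let $S'=\{x:x_1\in I'\}$, and let $b+\theta x_1$
be the random affine function given by that lemma for
$F(x_1)=\|f(x_1,\cdot)\|_p$. Let $s'\in\R^{d-1}$ be an independent
random vector with a fixed $C_c^\infty$ density $h'$; it is absent if
$d=1$. By (\ref{plan}), the function
$\rho_\infty(x,y)=\rho(x_1,y_1)h'(y')$ satisfies
\be\label{inf}
\|f\rho_\infty^{1/2}\|_p\,\|g\rho_\infty^{1/2}\|_{p'}\le
c\,(\|f\|_{L^p(S)}+\eta)\,\|g\|_{p'} .
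\ee

For $N\ge1$, let $\nu_N$ be the distribution of the line
$x\mapsto(Nb,N^2s')+N\theta x$, and put
\[
\rho_N(x,y)=N^{2d-1}\rho_{\nu_N}\big(x,(Ny_1,N^2y')\big).
\]
Since $1/p+1/p'=1$, we have
$\|f\|_{p,\nu_N}\|g\|_{p',\nu_N}=\|f\rho_N^{1/2}\|_p\|g\rho_N^{1/2}\|_{p'}$.
The function $\rho_N(x,\cdot)$ is the smooth density of the vector
$(b+\theta x_1,\,s'+\theta x'/N)$, convolved with an approximate
identity obtained by contracting $|\vp|^2$. Hence
$\rho_N\to\rho_\infty$ uniformly in $y$ and locally uniformly in $x$.
Moreover, for every $j$, we have $\rho_N\le C_j(1+|x|)^j(1+|y|)^{-j}$
with $C_j$ independent of $N$. By dominated convergence, or by
uniform convergence if $p'=\infty$, the product above tends to the
left-hand side of (\ref{inf}).

For fixed $N$, approximate $\nu_N$ weakly by finitely supported
probability measures on its support. The same two convergence
arguments apply. Since $\eta$ is arbitrary, the theorem follows.
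\end{proof}

\section{Wave packets and unconditional structure}

\subsection{Heuristics and definitions}
Suppose that $X$ contains a copy of one model space of profiles $w$
along each line. Lemma \ref{sq} and Theorem \ref{slab} then say that,
on average over lines, the form $[f,g]$ is local: it is small if $f$
is small near the support of $g$. If the profiles are analytic, this
is impossible. Indeed, modulo the annihilator of the model space, $g$
can be moved into any slab, while $f$ can be split into pieces each
of which is small on one slab. The next two definitions isolate the
properties that are needed.

\begin{definition}\label{rigid}
A pair $(\cA,\cB)$ of linear subspaces of $\cS(Y)$ is called {\it
rigid} if the following conditions hold.

(i) For every open slab $S'$, the space $\cB+C_c^\infty(S')$ is dense
in $\cS(Y)$ in the $L^{p'}$-norm.

(ii) There are a nonzero $f_0\in\cA$ and slabs $S_1,S_2,S_3$ such
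that for every $\eta>0$ one can write $f_0=f_1+f_2+f_3$, where
$f_i\in\cA$ and $\|f_i\|_{L^p(S_i)}<\eta$.
\end{definition}

\begin{definition}\label{carry}
A closed subspace $X\subset L^p(\R^n)$, where
$\R^n=Y\times Y\times\R^{n-2d}$, {\it carries} the pair $(\cA,\cB)$
if there are $\vp\in\cS(Y)$ and $\chi\in\cS(\R^{n-2d})$ of unit
$L^2$-norm ($\chi=1$ if $n=2d$) with the following property. For
every finite set of lines $\ell$ and every finite-dimensional space
$\cG\subset\cS(Y)$, there are linear maps
$T_\ell^{(j)}:\cG\to\cS(\R^n)$ and matrices $L_j\in GL(n,\R)$,
$j=1,2,\dots$, such that

(a) $T_\ell^{(j)}w\in X$ for $w\in\cG\cap\cA$, and $T_\ell^{(j)}w$ is
orthogonal to $X$ for $w\in\cG\cap\cB$;

(b) for each $w\in\cG$, as $j\to\infty$,
\[
|(T_\ell^{(j)}w)(L_j(x,y,z))|\to|w(x)\,\vp(y-\ell(x))\,\chi(z)|
\quad\text{in $L^1$ and in $L^\infty$}.
\]
\end{definition}

\subsection{The main criterion}

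\begin{theorem}\label{crit}
Let $p\ne2$. If a closed subspace $X\subset L^p(\R^n)$ carries a
rigid pair, then $X$ does not have l.u.st.
\end{theorem}

\begin{proof}
Suppose that $X$ has l.u.st. with constant $K$. Take $f_0$ and $S_i$
from Definition \ref{rigid}, with $\|f_0\|_2=1$, and take $S_i'$ from
Theorem \ref{slab}. Fix $\eta>0$. We make three choices in
succession. First, by (i), we write for $i=1,2,3$
\[
f_0=g_i+h_i+r_i,\qquad g_i\in C_c^\infty(S_i'),\quad h_i\in\cB,\quad
\|r_i\|_{p'}<\eta .
\]
Second, by (ii), we write $f_0=f_1+f_2+f_3$ with $f_i\in\cA$ and with
$\|f_i\|_{L^p(S_i)}\|g_i\|_{p'}$ as small as we please. Third, by
Theorem \ref{slab}, we find finitely supported probability measures
$\nu_i$ such that
\be\label{eta}
\|f_i\|_{p,\nu_i}\,\|g_i\|_{p',\nu_i}<\eta .
\ee

Let $\nu=\nu_1*\nu_2*\nu_3$, and let $\nu_i'$ be the convolution of
the two factors other than $\nu_i$. Apply Definition \ref{carry} to
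the support of $\nu$ and to the span $\cG$ of the functions
$f_i,g_i,h_i,r_i$. Fix $j$, write $T_\ell=T_\ell^{(j)}$, and apply
(\ref{lust}) to the span $X_0$ of all the functions $T_\ell f_i$.

We claim that for each $\ell$,
\be\label{key}
[T_\ell f_0,T_\ell f_0]\le2\sum_{i=1}^3
\big([T_\ell f_i,T_\ell g_i]+[T_\ell f_0,T_\ell r_i]\big).
\ee
It suffices to check this term by term. Fix $\mu$, and put
$\alpha_i=\lambda_\mu(T_\ell f_i)$ for $0\le i\le3$, and
\[
\beta=(\psi_\mu,T_\ell f_0),\qquad \beta_i=(\psi_\mu,T_\ell g_i),
\qquad\gamma_i=(\psi_\mu,T_\ell r_i).
\]
Then $\alpha_0=\alpha_1+\alpha_2+\alpha_3$. Since $\psi_\mu\in X$ is
orthogonal to $T_\ell h_i$, we have $\beta=\beta_i+\gamma_i$ for each
$i$. If $|\gamma_i|\ge|\beta|/2$ for some $i$, then
$|\alpha_0\beta|\le2|\alpha_0\gamma_i|$. Otherwise,
$|\beta|\le2|\beta_i|$ for all $i$, and
$|\alpha_0\beta|\le2\sum_{i=1}^3|\alpha_i\beta_i|$. This gives
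(\ref{key}).

For $w\in\cG$ and $\ell'\in\supp\nu_i'$, let
\[
Q_{i,\ell'}w=\Big(\int|T_{\ell+\ell'}w|^2\,d\nu_i(\ell)\Big)^{1/2}.
\]
We integrate (\ref{key}) against $\nu$. To the terms
$[T_\ell f_i,T_\ell g_i]$ we apply Lemma \ref{sq} for fixed $\ell'$,
absorbing the square roots of the masses of $\nu_i$ into the
functions. To the other terms we apply (\ref{triv}). The result is
\be\label{fin}
\begin{split}
\int\|T_\ell f_0\|_2^2\,d\nu(\ell)\le{}&cK\sum_{i=1}^3\int
\|Q_{i,\ell'}f_i\|_p\,\|Q_{i,\ell'}g_i\|_{p'}\,d\nu_i'(\ell')\\
&+2K\sum_{i=1}^3\int\|T_\ell f_0\|_p\,\|T_\ell r_i\|_{p'}\,d\nu(\ell).
\end{split}
\ee
This inequality no longer involves $\lambda_\mu$ and $\psi_\mu$. The
change of variable $L_j$ multiplies all its terms by the same factor.
Letting $j\to\infty$, and using (b) and (\ref{eta}), we obtain
\[
1\le cK\,\|\chi\|_p\|\chi\|_{p'}\,
\big(1+\|\vp\|_p\|\vp\|_{p'}\|f_0\|_p\big)\,\eta .
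\]
The functions $\chi,\vp,f_0$ do not depend on $\eta$, so this is
false for small $\eta$.
\end{proof}

\section{Curved spectra and Hardy spaces}

\subsection{Discussion}
It remains to find rigid pairs inside our spaces. For tube domains,
analyticity of the profiles comes from the boundary of the spectrum.
For the other domains, we keep the frequency inside the cone and use
holomorphy in the variable $u$. We treat the two models separately.

\subsection{The first model: one-sided spectrum}
Let $Y=\R$, and let $\cS_\pm$ consist of the Schwartz functions with
compact spectrum contained in $\pm(0,\infty)$.

\begin{lemma}\label{r1}
The pair $(\cS_+,\cS_-)$ is rigid.
\end{lemma}

\begin{proof}
Let $F$ be a function in $L^p$, or a finite measure if $p=1$, which
is orthogonal to $\cS_-+C_c^\infty(S')$. Then $F$ has spectrum in
$[0,\infty)$ and vanishes on $S'$. Its convolution with a smooth bump
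of small support extends to a bounded holomorphic function in the
upper half-plane, continuous up to the boundary and vanishing on an
interval. Hence $F=0$, and (i) follows from the Hahn--Banach theorem.

To prove (ii), take any nonzero $f_0\in\cS_+$, and let
$S_1=[-1/4,1/4]$ and $S_2=S_3=\pi+S_1$. Put $\alpha=(1-e^{ix})/2$,
$\beta=(1+e^{ix})/2$, and
\[
f_1=f_0\sum_{j\ge N}\binom{2N}j\alpha^j\beta^{2N-j},\qquad
f_2=f_0\sum_{j<N}\binom{2N}j\alpha^j\beta^{2N-j},\qquad f_3=0 .
\]
These functions belong to $\cS_+$ and add up to $f_0$. We have
$|\alpha|,|\beta|\le1$ everywhere, $|\alpha|\le1/8$ on $S_1$, and
$|\beta|\le1/8$ on $S_2$. Hence $|f_i|\le2^{-N}|f_0|$ on $S_i$.
\end{proof}

We call a closed set $\Lambda\subset\R^n$ {\it curved} if, in some
open set, it is given by an inequality $P\ge0$, where $P\in C^1$,
$\nabla P\ne0$, and the direction of $\nabla P$ is not constant along
some path in $\{P=0\}$. A ball in $\R^n$, $n\ge2$, is curved.

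\begin{theorem}\label{curved}
Let $\Lambda\subset\R^n$ be curved and $1\le p<\infty$, $p\ne2$. Let
$X$ be a closed subspace of $L^p(\R^n)$ whose elements have spectrum
in $\Lambda$, and which contains all Schwartz functions with compact
spectrum in the interior of $\Lambda$. Then $X$ does not have l.u.st.
\end{theorem}

\begin{proof}
We show that $X$ carries $(\cS_+,\cS_-)$ by magnifying the boundary,
as in Meyer's lemma in \cite{Fe}. Pass to a part of the path on which
the direction of $\nabla P$ is nonconstant and stays in an open
hemisphere. By the intermediate value theorem, there are linear
coordinates $\mathbf x=(x,y,z)\in\R\times\R\times\R^{n-2}$ with the
following property. For every $\theta\in(-1,1)$, there is a point
$\xi(\theta)$ of the path at which $\nabla P$ is a positive multiple
of a vector $(1,\theta,\gamma(\theta))$. We use the dual coordinates
for frequencies.

Choose $\vp$ and $\chi$ with compact spectra. Given $\cG$ and a
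finite set of lines, choose $\sigma>0$ so that $|\sigma\theta|<1$ for
all their slopes. For $\ell(x)=b+\theta x$ and $s,\tau>0$, we put
$\gamma=\gamma(\sigma\theta)$, $\xi=\xi(\sigma\theta)$, and
\begin{gather*}
W(x,y,z)=w(x)\,\vp(y/\sigma-\theta x-b)\,\chi(s(z-\gamma x)),\\
(T_\ell w)(\mathbf x)=e^{i\xi\cdot\mathbf x}\,W(\tau\mathbf x).
\end{gather*}
The last two factors of $W$ are constant along the vector
$(1,\sigma\theta,\gamma)$. Therefore, if $w\in\cS_\pm$, the spectrum
of $W$ is a compact subset of the half-space
$\{\zeta:\pm\nabla P(\xi)\cdot\zeta>0\}$. We have
$P(\xi+\tau\zeta)=\tau\nabla P(\xi)\cdot\zeta+o(\tau)$ uniformly on
compact sets, and $\cG$ is finite-dimensional. Thus, for fixed $s$
and small $\tau$, the spectrum of $T_\ell w$ lies in the interior of
$\Lambda$ for all $w\in\cG\cap\cS_+$, and outside $\Lambda$ for all
$w\in\cG\cap\cS_-$. This is (a).

For $L(x,y,z)=\tau^{-1}(x,\sigma y,z/s)$ we have
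\[
|(T_\ell w)(L(x,y,z))|=|w(x)\,\vp(y-\ell(x))\,\chi(z-s\gamma x)|,
\]
which gives (b) as $s\to0$. It remains to apply Lemma \ref{r1} and
Theorem \ref{crit}.
\end{proof}

\begin{corollary}
Let $\Lambda$ and $p$ be as above, and let $X_N$ be the space of
functions in $L^p(\mathbb T^n)$ with spectrum in $N\Lambda\cap\Z^n$.
Then the l.u.st. constants of $X_N$ tend to infinity as $N\to\infty$.
If $\Lambda$ is a cone, then $X_1$ does not have l.u.st.
\end{corollary}

\begin{proof}
Suppose that the constants are at most $K$ along a sequence
$N\to\infty$. In the proof of Theorem \ref{crit}, periodize the
Schwartz functions $T_\ell w$ with respect to $2\pi N\Z^n$. By the
Poisson summation formula, (a) holds for the dilated copy of $X_N$.
Hence (\ref{fin}) holds for the periodized functions. Letting
$N\to\infty$, we recover (\ref{fin}) on $\R^n$, and the same
contradiction follows. For a cone, $X_N=X_1$.
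\end{proof}

\subsection{The second model: Fock spaces}
Let $Y=\C^m$, with points $u=(u^1,\dots,u^m)$. We set
\begin{gather*}
\cA=\{F(u)e^{-|u|^2}\in\cS(Y):\ F\text{ is entire}\},\\
\cB=\Big\{\sum_{j=1}^m\Big(\frac{\partial}{\partial u^j}-\bar u^j\Big)h_j:\
h_j\in\cS(Y)\Big\}.
\end{gather*}
A tempered distribution $f$ is orthogonal to $\cB$ if and only if
$(\partial/\partial\bar u^j+u^j)f=0$ for all $j$, that is, if and
only if $e^{|u|^2}f$ is entire.

\begin{lemma}\label{r2}
The pair $(\cA,\cB)$ is rigid.
\end{lemma}

\begin{proof}
An entire function which vanishes on an open slab is zero. Hence (i)
follows from the Hahn--Banach theorem, as before.

To prove (ii), let $\omega_1,\omega_2,\omega_3$ be the cube roots of
unity, and put
\[
S_i=\{u:-2\le\operatorname{Re}(\omega_iu^1)\le-1\},\qquad
\phi_\zeta(u)=e^{\zeta u^1-|u|^2},\quad\zeta\in\C .
\]
We take $f_0=\phi_0$. Consider on $\cA$ the seminorm
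\[
q(f)=\inf\Big\{\sum_{i=1}^3\|f_i\|_{L^p(S_i)}:\ f=f_1+f_2+f_3,\ f_i\in\cA\Big\}.
\]
We have to show that $q(f_0)=0$. Let $\lambda$ be a linear functional
on $\cA$ such that $|\lambda|\le q$ and $\lambda(f_0)=q(f_0)$. Since
$\lambda$ is bounded in each of the norms $L^p(S_i)$, the function
$G(\zeta)=\lambda(\phi_\zeta)$ is entire and satisfies
\[
|G(\zeta)|\le c\,e^{|\zeta|^2/4},\qquad|G(t\omega_i)|\le c\,e^{-t},
\qquad|G(-t\omega_i)|\le c\,e^{2t}\qquad(t\ge0).
\]
These six rays divide the plane into sectors of opening $\pi/3$. If
$\omega$ is the unit vector bisecting one of them, then
$G(\zeta)e^{-4\bar\omega\zeta}$ is bounded on its sides and has order
at most $2<3$. By the Phragm\'en--Lindel\"of theorem, it is bounded
in the sector. Thus $G$ is of exponential type. We apply the same
theorem again, in the three sectors of opening $2\pi/3$ between the
rays $t\omega_i$, and find that $G$ is bounded. Since it tends to
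zero along these rays, $G\equiv0$, and $q(f_0)=G(0)=0$.
\end{proof}

\begin{theorem}\label{nontube}
Let $D$ be an irreducible bounded symmetric domain of rank at least
two which is not of tube type, and let $1\le p<\infty$, $p\ne2$. Then
$H^p(D)$ does not have l.u.st.
\end{theorem}

\begin{proof}
It suffices to show that the space $X$ in Lemma \ref{cay} carries the
pair $(\cA,\cB)$. We use (A) and (D). Since $V$ is simple and
$E\ne\{0\}$, the homomorphism $\xi\mapsto H_\xi$ is injective. The
operators $H_{e_1}$ and $H_{e_2}$ are orthogonal projections onto
nonzero mutually orthogonal subspaces $E_1$ and $E_2$. The relations
$e_{12}^2=e_1+e_2$ and $2e_i\circ e_{12}=e_{12}$ show that
$H_{e_{12}}$ interchanges $E_1$ and $E_2$ isometrically and vanishes
on $E_0=(E_1\oplus E_2)^\perp$. We identify both $E_1$ and $E_2$ with
$Y=\C^m$ by means of this isometry, and write $u=(u_1,u_2,u_0)$.

Given a line $\ell(x)=b+\theta x$, we take as the scaling parameter
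\[
\xi=(1+\theta^2)e_1+e_2-\theta e_{12}+(e-e_1-e_2).
\]
The corresponding $2\times2$ matrix is positive definite, so that
$\xi\in\Omega$, and
\be\label{form}
\langle H_\xi u,u\rangle=|u_1|^2+|u_2-\theta u_1|^2+|u_0|^2 .
\ee
Let $\vp(y)=c_0e^{-|y|^2}$, normalized in $L^2(Y)$, and let
\[
\vp_b(y)=c_0\exp(-|y|^2+2\langle y,b\rangle-|b|^2),
\]
where the inner product is linear in $y$. Then
$|\vp_b(y)|=\vp(y-b)$. For $w\in\cS(Y)$ we put
\[
W(u)=w(u_1)\,\vp_b(u_2-\theta u_1)\,e^{-|u_0|^2}.
\]
Using (\ref{form}) and the complex coordinates
$(u_1,\,u_2-\theta u_1,\,u_0)$, we see that $W\in\cF_\xi$ if
$w\in\cA$, and $W\perp\cF_\xi$ if $w\in\cB$.

We now spread $W$ over neighboring scales. For $a\in\Omega$, let
\[
W_a(u)=W(H_\xi^{-1/2}H_a^{1/2}u).
\]
This substitution is complex linear and takes the form
$\langle H_\xi u,u\rangle$ to $\langle H_au,u\rangle$. Hence
$W_a\in\cF_a$ if $w\in\cA$, and $W_a\perp\cF_a$ if $w\in\cB$. Fix a
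nonzero $\psi\in C_c^\infty(V)$, and for small $\tau>0$ define
\[
(T_\ell w)(u,t)=\int_V e^{i(\xi+\tau v)\cdot t}\,W_{\xi+\tau v}(u)\,\psi(v)\,dv .
\]
This is a Schwartz function. Its Fourier transform in $t$, at a
frequency $a$, is a scalar multiple of $W_a$ and vanishes outside a
small neighborhood of $\xi$. By (B), $T_\ell w\in\cH_0$ if $w\in\cA$,
and $T_\ell w\perp\cH^2$ if $w\in\cB$. In view of Lemma \ref{cay},
this gives (a).

As $\tau\to0$, the functions $W_{\xi+\tau v}(u)\psi(v)$ converge to
$W(u)\psi(v)$ in $\cS(E\times V)$. Consequently,
\[
e^{-i\xi\cdot t/\tau}(T_\ell w)(u,t/\tau)\to
W(u)\int_Ve^{iv\cdot t}\psi(v)\,dv\qquad\text{in }\cS(E\times V).
\]
This is (b), with $L(u,t)=(u,t/\tau)$ and
$\chi(u_0,t)=e^{-|u_0|^2}\int e^{iv\cdot t}\psi(v)\,dv$, once $\psi$
is normalized so that $\|\chi\|_2=1$. The result follows from Lemma
\ref{r2} and Theorem \ref{crit}.
\end{proof}

\subsection{Classification}

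\begin{theorem}\label{main}
Let $D$ be a bounded symmetric domain and $1\le p<\infty$, $p\ne2$.
The following statements are equivalent:

{\rm(i)} $H^p(D)$ has an unconditional basis;

{\rm(ii)} $H^p(D)$ has local unconditional structure;

{\rm(iii)} $D$ is a product of Euclidean balls.
\end{theorem}

\begin{proof}
Clearly, (i) implies (ii). Suppose that (iii) fails, so that $D$ has
an irreducible factor $D_1$ of rank at least two. Integration over
the Shilov boundaries of the other factors projects $H^p(D)$ onto
$H^p(D_1)$. Hence it suffices to show that $H^p(D_1)$ does not have
l.u.st. If $D_1$ is not of tube type, this is Theorem \ref{nontube}.

Let $D_1$ be of tube type. Near a boundary point $e-e'$, where $e'$
is a primitive idempotent, the set $\overline\Omega$ is given by
$\Delta\ge0$, and $\nabla\Delta(e-e')$ is a positive multiple of
$e'$. By (D), there is a nonconstant path of primitive idempotents.
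Thus $\overline\Omega$ is curved. By (B), the space $X$ in Lemma
\ref{cay} satisfies the assumptions of Theorem \ref{curved} with
$\Lambda=\overline\Omega$, and so it does not have l.u.st.

The implication from (iii) to (i) is a consequence of known results.
For $1\le p<\infty$, the space $H^p$ of a ball is isomorphic to $H^p$
of the disc \cite{Wo}, and the latter has an unconditional basis
\cite{Bo}, \cite{Ma}. If $(\phi_i)$ and $(\psi_j)$ are unconditional
bases of $H^p(D_1)$ and $H^p(D_2)$, then Fubini's theorem and
Khintchine's inequality in each variable give
\[
\Big\|\sum_{i,j}\alpha_{ij}\,\phi_i\otimes\psi_j\Big\|_p\asymp
\Big\|\Big(\sum_{i,j}|\alpha_{ij}\,\phi_i\otimes\psi_j|^2\Big)^{1/2}\Big\|_p .
\]
The products span a dense subspace of $H^p(D_1\times D_2)$, and hence
form an unconditional basis. Induction on the number of factors
completes the proof.
\end{proof}

\begin{corollary}
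Let $D$ be a bounded symmetric domain which is not a product of
balls, and let $1\le p<\infty$, $p\ne2$. Then $H^p(D)$ is not
isomorphic to a complemented subspace of a Banach lattice. In
particular, it is isomorphic neither to $L^p$ nor to the Hardy space
of a ball or a polydisc, and the Szeg\H o projection is unbounded on
$L^p(\Sigma)$.
\end{corollary}

\begin{proof}
All the spaces listed have l.u.st., whereas $H^p(D)$ does not. The
Szeg\H o projection maps polynomials in $z$ and $\bar z$ to
holomorphic polynomials. If it were bounded on $L^p(\Sigma)$, it
would be a projection onto $H^p(D)$.
\end{proof}

For domains of tube type, the last assertion is the known consequence
of \cite{Fe} recalled in the Introduction. We do not know an earlier
proof for the other irreducible domains. On products of balls, the
Szeg\H o projection is bounded for $1<p<\infty$ by \cite{KV}, so that
this list of exceptions is exact.

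\begin{thebibliography}{OOR}

\bibitem[BG]{BG} F. Ballesta Yag\"ue and G. Garrig\'os, {\it Local
cone multipliers and Cauchy--Szeg\"o projections in bounded symmetric
domains}, arXiv:2405.17997.

\bibitem[BK]{BK} M. Bateman and N. H. Katz, {\it Kakeya sets in
Cantor directions}, Math. Res. Lett. {\bf 15} (2008), 73--81.

\bibitem[BB]{BB} D. B\'ekoll\'e and A. Bonami, {\it Estimates for the
Bergman and Szeg\"o projections in two symmetric domains of $\C^n$},
Colloq. Math. {\bf 68} (1995), 81--100.

\bibitem[Bo]{Bo} R. P. Boas, {\it Isomorphism between $H^p$ and
$L^p$}, Amer. J. Math. {\bf 77} (1955), 655--656.

\bibitem[Ca]{Ca} L. Carleson, {\it An explicit unconditional basis in
$H^1$}, Bull. Sci. Math. {\bf 104} (1980), 405--416.

\bibitem[DJT]{DJT} J. Diestel, H. Jarchow, and A. Tonge, {\it
Absolutely summing operators}, Cambridge Univ. Press, 1995.

\bibitem[FK]{FK} J. Faraut and A. Kor\'anyi, {\it Analysis on
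symmetric cones}, Clarendon Press, Oxford, 1994.

\bibitem[Fe]{Fe} C. Fefferman, {\it The multiplier problem for the
ball}, Ann. of Math. {\bf 94} (1971), 330--336.

\bibitem[GL]{GL} Y. Gordon and D. R. Lewis, {\it Absolutely summing
operators and local unconditional structures}, Acta Math. {\bf 133}
(1974), 27--48.

\bibitem[JLS]{JLS} W. B. Johnson, J. Lindenstrauss, and G.
Schechtman, {\it On the relation between several notions of
unconditional structure}, Israel J. Math. {\bf 37} (1980), 120--129.

\bibitem[Kei]{Kei} U. Keich, {\it On $L^p$ bounds for Kakeya maximal
functions and the Minkowski dimension in $\R^2$}, Bull. London Math.
Soc. {\bf 31} (1999), 213--221.

\bibitem[Ket]{Ket} T. Ketonen, {\it On unconditionality in $L_p$
spaces}, Ann. Acad. Sci. Fenn. Ser. A I Math. Dissertationes {\bf 35}
(1981).

\bibitem[KT]{KT} R. Komorowski and N. Tomczak-Jaegermann, {\it Banach
spaces without local unconditional structure}, Israel J. Math. {\bf
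89} (1995), 205--226.

\bibitem[Ko]{Ko} A. Kor\'anyi, {\it The Poisson integral for
generalized half-planes and bounded symmetric domains}, Ann. of Math.
{\bf 82} (1965), 332--350.

\bibitem[KS]{KS} A. Kor\'anyi and E. M. Stein, {\it $H^2$ spaces of
generalized half-planes}, Studia Math. {\bf 44} (1972), 379--388.

\bibitem[KV]{KV} A. Kor\'anyi and S. V\'agi, {\it Singular integrals
on homogeneous spaces and some problems of classical analysis}, Ann.
Scuola Norm. Sup. Pisa {\bf 25} (1971), 575--648.

\bibitem[KW]{KW} A. Kor\'anyi and J. A. Wolf, {\it Realization of
Hermitian symmetric spaces as generalized half-planes}, Ann. of Math.
{\bf 81} (1965), 265--288.

\bibitem[LT]{LT} J. Lindenstrauss and L. Tzafriri, {\it Classical
Banach spaces II}, Springer, 1979.

\bibitem[Ma]{Ma} B. Maurey, {\it Isomorphismes entre espaces $H_1$},
Acta Math. {\bf 145} (1980), 79--120.

\bibitem[OOR]{OOR} G. \'Olafsson, E. Ournycheva, and B. Rubin, {\it
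Multiscaled wavelet transforms, ridgelet transforms, and Radon
transforms on the space of matrices}, arXiv preprint, September 2004.

\bibitem[Pe]{Pe} A. Pe\l czy\'nski, {\it Banach spaces of analytic
functions and absolutely summing operators}, CBMS Regional Conf. Ser.
in Math. {\bf 30}, Amer. Math. Soc., 1977.

\bibitem[Pi]{Pi} G. Pisier, {\it Some results on Banach spaces
without local unconditional structure}, Compositio Math. {\bf 37}
(1978), 3--19.

\bibitem[Sa]{Sa} I. Satake, {\it Algebraic structures of symmetric
domains}, Iwanami Shoten and Princeton Univ. Press, 1980.

\bibitem[St]{St} E. M. Stein, {\it Some problems in harmonic analysis
suggested by symmetric spaces and semi-simple groups}, Actes du
Congr\`es International des Math\'ematiciens (Nice, 1970), Tome 1,
173--189.

\bibitem[Wo]{Wo} P. Wojtaszczyk, {\it Hardy spaces on the complex
ball are isomorphic to Hardy spaces on the disc, $1\le p<\infty$},
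Ann. of Math. {\bf 118} (1983), 21--34.

\end{thebibliography}

\end{document}
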